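\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}

\title[Non-uniqueness of piecewise constant Euler flows]{Non-uniqueness of piecewise constant entropy solutions to the multi-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that entropy solutions of the two-dimensional compressible Euler equations can fail to be unique among flows made of finitely many constant states separated by straight Lax shocks. The examples exist for genuinely nonlinear gases such that $p(\rho)/\sqrt\rho$ is not monotone, including the supercritical van der Waals gas. For suitable pressure laws all the shocks are uniformly stable. For radial inflow in dimensions two and three we find the exact threshold, which is McCann's displacement convexity condition. Each of the competing radial solutions is a limit of Navier--Stokes flows. Thus the weak-BV uniqueness principle of the $a$-contraction theory does not extend to several dimensions.
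\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the barotropic Euler equations in dimension $d\in\{2,3\}$,
\begin{equation}\label{euler}
\rho_t+\dv(\rho u)=0,\qquad (\rho u)_t+\dv(\rho u\otimes u)+\nabla p(\rho)=0,\qquad t>0,\ x\in\RR^d,
\end{equation}
together with the entropy inequality
\begin{equation}\label{entropy}
\eta_t+\dv\big((\eta+p)u\big)\le0,\qquad \eta=\tfrac12\rho|u|^2+\rho e(\rho),\qquad e'=p/\rho^2 .
\end{equation}
An \emph{entropy solution} is a weak solution of \eqref{euler}, \eqref{entropy} which is continuous in time with values in $L^1_{loc}$, and whose states lie in a compact set away from the vacuum.

The hypotheses on $p$ are listed in Assumption \ref{assum}. The main ones are hyperbolicity, $p'>0$, and genuine nonlinearity, $(\rho p)''>0$. They hold for $p=\rho^\gamma$, $\gamma\ge1$. They also hold for the van der Waals law, written in reduced variables as
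\begin{equation}\label{vdw}
p=\frac{8T\rho}{3-\rho}-3\rho^2,\qquad 0<\rho<3,
\end{equation}
at any fixed temperature $T>2187/2048\approx1.068$. Such a temperature is above the critical value $T=1$, so there is no phase transition.

In one dimension, a little regularity makes the entropy inequality an effective selection principle. For genuinely nonlinear gases, shocks are stable up to a shift among bounded entropy solutions with strong traces \cite{LV}. Golding, Krupa and Vasseur \cite{GKV} obtained sharp weights in the underlying $a$-contraction estimate. With these, Chen, Krupa and Vasseur \cite{CKV} proved that small BV solutions of $2\times2$ systems are unique and stable in the same class. See \cite{CFK} for the full Euler system, \cite{Cheng} for large isothermal data, and \cite{Krupa} for the role of the trace condition. In a parallel theory, the competitors are inviscid limits of Navier--Stokes flows \cite{KV}.

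In several dimensions, convex integration produces non-unique entropy solutions \cite{DS,CDK,KM,GK}. These solutions are built from oscillations at infinitely many scales. They leave open the possibility that uniqueness returns for BV solutions, or at least for solutions with finitely many shocks, or for inviscid limits. We show that all three possibilities fail. The relevant quantity is
\begin{equation}\label{g}
g_d(\rho)=\frac{p(\rho)}{\rho^{1-1/d}} .
\end{equation}

\begin{theorem}\label{thm_main}
Let $p$ satisfy Assumption \ref{assum}, and suppose that $g_2'<0$ at some density. For every large integer $N$ there is an initial datum on $\RR^2$, constant on each of at most $2N$ sectors with vertex at the origin, which has two distinct entropy solutions with the following properties.
\begin{itemize}
\item[(a)] Each is a function of $x/t$ which is constant on each of finitely many polygons, some of them unbounded.
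\item[(b)] Every discontinuity is a Lax shock. In particular, there are no vortex sheets.
\end{itemize}
Moreover, for each $\gamma>1$ there is such a pressure law, equal to a multiple of $\rho^\gamma$ near every density that occurs, for which all the shocks in both solutions are uniformly stable in the sense of Majda.
\end{theorem}

Solutions independent of $x_3$ give the same statement in $\RR^3$. The theorem applies to \eqref{vdw} for $2187/2048<T<9/8$. It has a counterpart for the full Euler system, in which energy is conserved and the specific entropy increases along the flow.

\begin{corollary}\label{cor}
Consider the full Euler system in $\RR^2$ for the gas with pressure \eqref{vdw} and internal energy $e=c_vT-3\rho$. If $c_v$ is large enough, some Riemann datum has two distinct admissible solutions satisfying \textup{(a)}, with all temperatures above $2187/2048$. Their discontinuities are Lax shocks, and vortex sheets which are common to both solutions.
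\end{corollary}

Our second result identifies the mechanism. Consider the uniform radial inflow of Noh \cite{Noh}:
\begin{equation}\label{noh}
\rho(0,x)=\rho_0>0,\qquad u(0,x)=-V_0\,x/|x|,\qquad V_0>0 .
\end{equation}

\begin{definition}
A \emph{Noh solution} is a radial entropy solution, depending only on $x/t$, with one Lax shock at $|x|=\sigma t$. Inside the shock the gas is at rest with constant density. Outside, the flow is smooth and $|x/t-u|$ exceeds the sound speed.
\end{definition}

\begin{theorem}\label{thm_radial}
Let $p$ satisfy Assumption \ref{assum} and let $d\in\{2,3\}$.
\begin{itemize}
\item[(a)] If $g_d$ is nondecreasing, each datum \eqref{noh} has at most one Noh solution.
\item[(b)] Otherwise, there are at least two Noh solutions for all $(\rho_0,V_0)$ in a nonempty open set.
\item[(c)] If in case \textup{(b)} the sound speed is also bounded below near the vacuum, there is a Lipschitz initial datum with two entropy solutions. They are locally Lipschitz for $t<1$, and smooth on both sides of a single spherical shock for $t>1$.
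\end{itemize}
\end{theorem}

The monotonicity of $g_d$ is McCann's condition for displacement convexity of the internal energy \cite{McCann}. For \eqref{vdw} in $\RR^3$, parts (b) and (c) apply when $2187/2048<T<6/5$.

Viscosity does not exclude any of these solutions. Fix $\theta\in(0,1]$ and consider
\begin{equation}\label{NS}
\rho_t+\dv(\rho u)=0,\qquad \rho(u_t+u\cdot\nabla u)+\nabla p=\nu\big(\theta\Delta u+(1-\theta)\nabla\dv u\big).
\end{equation}

\begin{theorem}\label{thm_visc}
Let $p$ satisfy Assumption \ref{assum}, and let $U$ be any Noh solution. There are $\nu_n\to0$ and smooth radial solutions $U_n$ of \eqref{NS} on $[0,1]\times\RR^d$, with viscosity $\nu_n$ and with values in a fixed compact set away from the vacuum, such that $U_n\to U$ in $C([0,1];L^2_{loc})$.
\end{theorem}

In the setting of Theorem \ref{thm_radial}(b), two sequences of Navier--Stokes solutions therefore have different limits, although their initial data have the same limit. As in \cite{KV}, the viscous data depend on the viscosity. Planar shocks behave differently; see \cite{CCVW} for their uniqueness among inviscid limits in two dimensions.

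\vskip0.2cm
The closest earlier work is by Elling \cite{Elling1}. He gave numerical evidence that a piecewise constant datum for a two-dimensional ideal gas has two self-similar entropy solutions. To our knowledge, no example with finitely many shocks has been proved for \eqref{euler} with a genuinely nonlinear pressure. Theorem \ref{thm_main} provides one, but it does not settle Elling's example. Polytropic gases with $\gamma\geq1$ have increasing $g_d$, and we leave the question open for them.

Non-uniqueness of other kinds is classical. For some equations of state, the one-dimensional Riemann problem for the full Euler system has several solutions \cite{Smith}. In elastodynamics a cavity can open \cite{PS}. In Theorem \ref{thm_main}, by contrast, one-dimensional Riemann problems are uniquely solvable and the density stays positive. Reflection patterns in which a straight shock meets the opposite wall at a right angle appear in \cite{Elling2}. Radial self-similar flows are studied in \cite{ZZ}, and the Noh problem for general equations of state in \cite{VG}. The time reversal used for Theorem \ref{thm_radial}(c) is taken from \cite{CDK}. The proof of Theorem \ref{thm_visc} follows the scheme of \cite{GX}. It uses the effective velocity as in \cite{HH}, and a weighted damping estimate as in \cite{MZ}.

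\section{Proof Outline}

The following picture motivates both constructions. Suppose a thin, fast stream is stopped in a dense core of radius $R$. The enclosed mass hardly depends on $R$, so the core density is proportional to $R^{-d}$. The ram pressure of the stream is proportional to $R^{1-d}$. The pressure balance thus reads $g_d(\rho)=\mathrm{const}$. If $g_d$ is not monotone, the same stream supports both a large light core and a small heavy one.

For Theorem \ref{thm_main} we realize this with a single reflection in a narrow wedge. In the plane of $\xi=x/t$, let
$$
e_1=(1,0),\qquad e_2=(\cos\alpha,\sin\alpha),\qquad \chi=\cos\alpha .
$$
The wedge is the sector between the two \emph{walls} $\RR_+e_1$ and $\RR_+e_2$. Given $0<r_1<\chi r_0$, define
$$
P=r_0e_1,\qquad Q=r_1e_2,\qquad P'=\chi r_0e_2,\qquad Q'=\chi r_1e_1 .
$$
Then $P'$ and $Q'$ are the orthogonal projections of $P$ and $Q$ on the opposite walls, and $Q$ lies between the origin $O$ and $P'$. The first proposition gives two ways to stop the same stream.

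\begin{proposition}\label{prop_inner}
Let $\rho_A<\rho_B^0$ satisfy $g_2(\rho_A)=g_2(\rho_B^0)$ and $g_2'(\rho_B^0)\ne0$. For every small $\alpha>0$ there are radii $0<r_1<\chi r_0$ and states $(\rho,u)$,
$$
U_0=(\eps,-Ve_2),\qquad U_1=(\eps R,-We_1),\qquad U_A=(\rho_A,0),\qquad U_B=(\rho_B,0),
$$
with $V,W>0$, such that the following are Lax shocks whose upstream side faces away from $O$:
$$
PP':\ U_0\to U_A,\qquad PQ:\ U_0\to U_1,\qquad QQ':\ U_1\to U_B .
$$
As $\alpha\to0$, we have $\eps\to0$, $\eps R\to0$ and $\rho_B\to\rho_B^0$.
\end{proposition}

The second proposition continues the stream to infinity.

\begin{proposition}\label{prop_outer}
Let $0<\alpha<\pi/2$, $V>0$ and $r_0>0$, and suppose that $|P+Ve_2|$ exceeds the sound speed of $U_0=(\eps,-Ve_2)$. Then the part of the wedge beyond $PP'$ can be divided into finitely many constant states by a broken line of Lax shocks. The line starts at $P$, bounces between the walls, and ends with a half line. The state next to $PP'$ is $U_0$, and all densities are at most $\eps$. Each state meets one wall along a segment or a half line, and its velocity is parallel to that wall.
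\end{proposition}

Section \ref{secAssum} contains the hypotheses and the facts on shocks. In Section \ref{secMain} we deduce Theorem \ref{thm_main} from the two propositions. These are proved in Section \ref{secProp}, along with Corollary \ref{cor}. Sections \ref{secRadial} and \ref{secVisc} prove Theorems \ref{thm_radial} and \ref{thm_visc}. We use the following conventions.
\begin{itemize}
\item The sound speed is $c=\sqrt{p'}$, the specific volume is $\tau=1/\rho$, and $\pp(\tau)=p(1/\tau)$.
\item Subscripts $-$ and $+$ denote the upstream and downstream sides of a shock.
\item Auxiliary letters are local to each section.
\end{itemize}

\section{Assumptions and preliminaries}\label{secAssum}

\begin{assumption}\label{assum}
The pressure is smooth on an interval $(0,\rho_{\max})$, where $\rho_{\max}\le\infty$, and satisfies:
\begin{itemize}
\item[(a)] $p'>0$;
\item[(b)] $(\rho p)''>0$, or equivalently $\pp''>0$, or equivalently $(\rho c)'>0$;
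\item[(c)] $p(0+)=0$, and $c$ is bounded as $\rho\to0$.
\end{itemize}
\end{assumption}

By (c), $p=O(\rho)$ near the vacuum, so $g_d(0+)=0$.

For \eqref{vdw} we have
$$
p'=\frac{24T}{(3-\rho)^2}-6\rho,\qquad (\rho p)''=\frac{144T}{(3-\rho)^3}-18\rho .
$$
Since $\max\rho(3-\rho)^2=4$ and $\max\rho(3-\rho)^3=2187/256$, Assumption \ref{assum} holds for $T>2187/2048$. At $\rho=1$ we have $p=4T-3$ and $p'=6T-6$. Hence $g_2'(1)<0$ for $T<9/8$, and $g_3'(1)<0$ for $T<6/5$.

For $\rho_-<\rho_+$, define
\begin{equation}\label{jDelta}
j=\sqrt{\frac{p_+-p_-}{\tau_--\tau_+}},\qquad \delta=j(\tau_--\tau_+)=\sqrt{(p_+-p_-)(\tau_--\tau_+)} .
\end{equation}
Consider a front $\xi\cdot n=\sigma$, where the unit normal $n$ points upstream. The Rankine--Hugoniot conditions are
\begin{equation}\label{RH}
\sigma-u_\pm\cdot n=j\tau_\pm,\qquad u_+-u_-=\delta\, n .
\end{equation}

\begin{lemma}\label{lem_shock}
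Every jump satisfying \eqref{RH} with $\rho_-<\rho_+$ satisfies \eqref{entropy} and the Lax inequalities $j\tau_->c_-$ and $j\tau_+<c_+$.
\end{lemma}

\begin{proof}
The Lax inequalities say that $-\pp'(\tau_-)<j^2<-\pp'(\tau_+)$. The energy dissipated per unit area and time is
$$
j\Big[\tfrac12(p_++p_-)(\tau_--\tau_+)-\int_{\tau_+}^{\tau_-}\pp\,d\tau\Big].
$$
Both claims follow from the strict convexity of $\pp$.
\end{proof}

By Majda's criterion \cite{Majda}, such a shock is uniformly stable in several dimensions if $(j\tau_+/c_+)^2(\rho_+/\rho_--1)<1$. By \eqref{jDelta}, this inequality is equivalent to
\begin{equation}\label{majda}
p_+-p_-<\rho_+p'(\rho_+).
\end{equation}

\section{Proof of Theorem \ref{thm_main}}\label{secMain}

\noindent{\bf Step 1: Two flows in a wedge.}
Choose $\rho_B^0$ with $g_2'(\rho_B^0)<0$. Then $g_2>g_2(\rho_B^0)$ just to the left of $\rho_B^0$. Since $g_2(0+)=0$, there is $\rho_A<\rho_B^0$ with $g_2(\rho_A)=g_2(\rho_B^0)$. Apply Proposition \ref{prop_inner} with $\alpha=\pi/N$ and $N$ large.

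The point $P$ lies on the shock $PP'$, whose upstream state is $U_0$. Lemma \ref{lem_shock} therefore gives $|P+Ve_2|>c(\eps)$. Use Proposition \ref{prop_outer} to fill the wedge beyond $PP'$. We fill the remaining triangle $OPP'$ in two ways.
\begin{itemize}
\item Solution $A$ equals $U_A$ in all of $OPP'$.
\item Solution $B$ equals $U_B$ in $OQ'Q$, equals $U_1$ in $Q'PQ$, and equals $U_0$ in $QPP'$.
\end{itemize}
In both cases every jump inside the wedge is a Lax shock. Whenever a state meets a wall along a segment, its velocity is parallel to that wall.

\vskip0.2cm
\noindent{\bf Step 2: Reflection.}
Since $\alpha=\pi/N$, the reflections in the two walls tile the plane with $2N$ copies of the wedge. Extend $A$ and $B$ by these reflections. A velocity parallel to a wall is fixed by the reflection in it, so no jump is created along the walls.

We obtain piecewise constant functions of $x/t$ which satisfy \eqref{RH} on every face. By the divergence theorem and Lemma \ref{lem_shock}, they are entropy solutions. They differ near $\xi=0$ and agree for large $|\xi|$, so they have the same limit as $t\to0$. In each wedge this limit takes at most two values, separated by the direction of the final half line. Adjacent sectors merge across the walls, which leaves at most $2N$ sectors.

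\vskip0.2cm
\noindent{\bf Step 3: Uniformly stable shocks.}
Let $\gamma>1$. We prescribe $\Gamma(s)=\rho p'/p$ as a smooth function of $s=\log\rho$, and normalize $p(1)=1$. Assumption \ref{assum}(b) becomes $1+\Gamma+\Gamma'/\Gamma>0$, and $(\log g_2)_s=\Gamma-\frac12$.

Take $\Gamma=\gamma$ for $s\le0$. Let it decrease to $1/4$, keeping $|\Gamma'|<\Gamma$. Hold it at $1/4$ on a long interval. Then let it increase to $\gamma$, and set $\Gamma=\gamma$ for $\rho\ge\rho_1$. Assumption \ref{assum} holds, and $g_2(\rho_1)<g_2(1)$ if the middle interval is long enough.

Choose $\rho_B^0>\rho_1$ with $g_2(\rho_B^0)<g_2(1)$, and then $\rho_A<1$ with $g_2(\rho_A)=g_2(\rho_B^0)$. Since $g_2'(\rho_B^0)>0$, Proposition \ref{prop_inner} applies to this pair, and we repeat Steps 1 and 2. For large $N$, all densities lie in $(0,1)\cup(\rho_1,\infty)$. There $\rho p'=\gamma p>p$, so \eqref{majda} holds at every shock. \qed

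\section{Proofs of Propositions \ref{prop_inner} and \ref{prop_outer}}\label{secProp}

\subsection{Proof of Proposition \ref{prop_inner}}
We take $\eps$ as the parameter and treat $\chi$, $R$ and $\rho_B$ as unknowns. Write $p_A=p(\rho_A)$ and $p_B=p(\rho_B)$.

\vskip0.2cm
\noindent{\bf Step 1: The shocks $PP'$ and $QQ'$.}
These have normals $e_2$ and $e_1$, and lie at distances $\chi r_0$ and $\chi r_1$ from $O$. Both satisfy \eqref{RH} if we set
$$
V=\frac v{\sqrt\eps},\qquad W=\frac w{\sqrt\eps},\qquad \chi r_0=\sqrt\eps\,a,\qquad \chi r_1=\sqrt\eps\,b,
$$
where $v,w>0$ and
\begin{equation}\label{vwab}
\begin{aligned}
v^2&=\big(p_A-p(\eps)\big)\Big(1-\frac\eps{\rho_A}\Big),& a&=\frac{v}{\rho_A-\eps},\\
w^2&=\big(p_B-p(\eps R)\big)\Big(\frac1R-\frac\eps{\rho_B}\Big),& b&=\frac{Rw}{\rho_B-\eps R}.
\end{aligned}
\end{equation}

\noindent{\bf Step 2: The shock $PQ$.}
Write the line $PQ$ as $\xi\cdot n=\sigma$ with $\sigma>0$. Then $n\cdot e_1=\sigma/r_0$ and $n\cdot e_2=\sigma/r_1$. For $R>1$, \eqref{RH} is equivalent to three conditions:
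\begin{itemize}
\item the mass flux is continuous: $\eps(1+V/r_1)=\eps R(1+W/r_0)$;
\item the velocity jump is normal: $(Ve_2-We_1)\cdot(P-Q)=0$;
\item its size is given by \eqref{jDelta}: $|Ve_2-We_1|=\delta$.
\end{itemize}
In the scaled variables, these read $F_1=F_2=F_3=0$, where
\begin{equation}\label{F}
\begin{aligned}
F_1&=\chi(va-Rwb)-\eps(R-1)ab,\\
F_2&=v(\chi a-b)-w(a-\chi b),\\
F_3&=v^2+w^2-2\chi vw-\big(p(\eps R)-p(\eps)\big)(1-1/R).
\end{aligned}
\end{equation}
By Assumption \ref{assum}(c), $F$ and its first derivatives in $(\chi,R,\rho_B)$ are continuous up to $\eps=0$.

\vskip0.2cm
\noindent{\bf Step 3: The limit $\eps=0$.}
Take
$$
\chi=1,\qquad \rho_B=\rho_B^0,\qquad R=p_B/p_A>1 .
$$
Then $v=w$, so $F_2=F_3=0$. The identity $g_2(\rho_A)=g_2(\rho_B^0)$ means that $\rho_B=R^2\rho_A$. Hence $b=a/R$ and $F_1=0$.

At $\eps=0$ we have $R=p_B/w^2$, so $(\chi,w,\rho_B)$ are local coordinates. In these coordinates $Rwb=g_2(\rho_B)^2/w^2$. At the point above,
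$$
\frac{\partial(F_3,F_2,F_1)}{\partial(\chi,w,\rho_B)}=
\begin{pmatrix}
-2v^2&0&0\\ \ast&-(a-b)&0\\ \ast&\ast&-(g_2^2)'(\rho_B^0)/w^2
\end{pmatrix}.
$$
This matrix is invertible. The implicit function theorem gives a solution $(\chi,R,\rho_B)$ of $F=0$, continuous in $\eps\in[0,\eps_0]$. For small $\eps_0$ it satisfies $b<\chi a$ and $\eps<\eps R<\min(\rho_A,\rho_B)$. In particular $r_1<\chi r_0$, and all three jumps are Lax shocks by Lemma \ref{lem_shock}.

\vskip0.2cm
\noindent{\bf Step 4: The angle.}
The equation $F_2=0$ gives $(v-w)(a-\chi b)=v(1-\chi)(a+b)$. Thus $v-w=O(|1-\chi|)$. For $\eps>0$, the equation $F_3=0$ gives
$$
0<(v-w)^2+2(1-\chi)vw=(1-\chi)\big(2vw+O(|1-\chi|)\big).
$$
Hence $\chi<1$ for small $\eps>0$. The function $\alpha(\eps)=\arccos\chi$ is continuous, positive for $\eps>0$, and zero at $\eps=0$. It therefore takes every small positive value, and $\eps\to0$ as $\alpha\to0$. \qed

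\subsection{Proof of Proposition \ref{prop_outer}}

\noindent{\bf Step 1: One shock.}
Suppose we are given a state $(\rho_+,-V_+e_2)$ with $V_+>0$, and a point $re_1$, such that $q=re_1+V_+e_2$ satisfies $|q|>c_+$. Let $\vartheta\in(0,\alpha)$ be the angle of $q$.

For $0<\rho_-<\rho_+$ we have $j\tau_+<c_+<|q|$. So we can define $\beta\in(\vartheta,\vartheta+\pi/2)$ by
$$
|q|\sin(\beta-\vartheta)=j\tau_+ .
$$
The line through $re_1$ with direction $(\cos\beta,\sin\beta)$ has normal $n=(\sin\beta,-\cos\beta)$. It satisfies \eqref{RH} with $u_-=-V_+e_2-\delta n$. This velocity is parallel to $e_1$ exactly when
\begin{equation}\label{deflect}
\delta\cos\beta=V_+\sin\alpha .
\end{equation}
As $\rho_-\to\rho_+$, we have $\delta\to0$. As $\rho_-\to0$, we have $j\to0$, $\beta\to\vartheta$ and $\delta\to\infty$. Hence \eqref{deflect} has a solution. For it, $\beta<\pi/2$ and
$$
u_-=-(\chi V_++\delta\sin\beta)e_1 .
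$$

\noindent{\bf Step 2: Iteration.}
Start from $U_0$ and $P$. If $\beta\le\alpha$, the half line issuing from $re_1$ stays in the wedge. We put the upstream state between it and $\RR_+e_1$, and stop.

If $\beta>\alpha$, the shock meets the other wall at $r'e_2$, where
$$
r'=\frac{r\sin\beta}{\sin(\beta-\alpha)}>\frac r\chi .
$$
This point lies on the shock, so $|r'e_2-u_-|\ge j\tau_->c_-$. We can therefore repeat Step 1 for the upstream state at $r'e_2$, with the walls exchanged.

\vskip0.2cm
\noindent{\bf Step 3: Termination.}
The densities decrease along the iteration. Whenever $\beta>\alpha$,
$$
r\sin\alpha<r\sin\beta+V_+\sin(\beta-\alpha)=q\cdot n=j\tau_+<\sup_{(0,\eps]}c<\infty .
$$
Since $r$ grows by at least the factor $1/\chi$ at each bounce, the iteration stops after finitely many steps. \qed

\subsection{Proof of Corollary \ref{cor}}
Fix $T_0\in(2187/2048,9/8)$ and put $\kappa=1/c_v$. For the full system, a shock satisfies \eqref{RH} together with the Hugoniot relation
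\begin{equation}\label{hug}
T_+-T_-=\kappa\Big[3(\rho_+-\rho_-)+\tfrac12(p_++p_-)(\tau_--\tau_+)\Big].
\end{equation}
This relation is linear in $T_+$. On compact sets of densities it defines $T_+=T_-+O(\kappa)$ smoothly.

Give $U_0$ the temperature $T_0$, and define the temperatures of $U_A$, $U_1$ and $U_B$ by \eqref{hug}. The remaining conditions are \eqref{vwab} and $F=0$, with the three downstream pressures perturbed by $O(\kappa)$ in $C^1$.

For the isothermal law at $T_0$, choose $N$ and $0<\eps_1<\eps_2$ with $\alpha(\eps_1)<\pi/N<\alpha(\eps_2)$, such that the Jacobian of $F$ is invertible along the branch on $[\eps_1,\eps_2]$. For small $\kappa$ this branch persists, continuously in $\eps$. So it still contains a point with $\alpha=\pi/N$.

The sound speed converges to the isothermal one as $\kappa\to0$, so the strict Lax inequalities persist. The specific entropy is $S=c_v\log T+\frac83\log(3\tau-1)$. By \eqref{hug}, $T_0(S_+-S_-)$ converges to the positive bracket in the proof of Lemma \ref{lem_shock}. The three shocks are thus admissible.

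To reach infinity, use the half line from $P$ in the direction $P+Ve_2$, which stays in the wedge. Between it and $\RR_+e_1$, place gas with the density and temperature of $U_0$ and with velocity $P$. On both sides of the half line, $\xi-u$ is tangent to it, and the pressures agree. So it is a vortex sheet. Reflect as in Section \ref{secMain}. \qed

\section{Proof of Theorem \ref{thm_radial}}\label{secRadial}

Now let $\xi=|x|/t$. Write $u=-w(\xi)\,x/|x|$ and $q=\xi+w$. Smooth flows satisfy
\begin{equation}\label{ode0}
q\rho'+\rho w'+(d-1)\frac{\rho w}{\xi}=0,\qquad \rho qw'+c^2\rho'=0 .
\end{equation}
For $q>c$ this is equivalent to
\begin{equation}\label{ode}
w'=\frac{(d-1)c^2w}{\xi(q^2-c^2)},\qquad \frac{\rho'}{\rho}=-\frac{(d-1)qw}{\xi(q^2-c^2)} .
\end{equation}
In the variable $1/\xi$, the system is regular at $\xi=\infty$. Hence \eqref{noh} determines a unique \emph{outer flow} on a maximal interval $(\xi_0,\infty)$ where $q>c$. It has $w>0$ and depends continuously on $(\rho_0,V_0)$. Along it, define
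$$
\rho_*(\xi)=\frac{\rho q}{\xi}>\rho,\qquad p_*(\xi)=p(\rho)+\rho qw .
$$
By \eqref{RH} and Lemma \ref{lem_shock}, Noh solutions correspond exactly to the roots $\sigma>\xi_0$ of
\begin{equation}\label{root}
p(\rho_*(\sigma))=p_*(\sigma).
\end{equation}
The core density is then $\rho_*(\sigma)$.

\vskip0.2cm
\noindent{\bf Step 1: Proof of (a).}
From \eqref{ode0} we get $(\rho q)'=\rho-(d-1)\rho w/\xi$. Therefore
$$
\rho_*'=-\frac{d\rho w}{\xi^2}<0,\qquad p_*'=\rho w\Big(1-\frac{(d-1)w}{\xi}\Big),
$$
and
$$
\rho_*p_*'-\Big(1-\frac1d\Big)p_*\rho_*'=\frac{\rho^2qw}{\xi}+\frac{(d-1)p\rho w}{\xi^2}>0 .
$$
Thus $p_*/\rho_*^{1-1/d}$ is strictly increasing in $\xi$. If $g_d$ is nondecreasing, then $g_d(\rho_*)$ is nonincreasing in $\xi$. So \eqref{root} has at most one root.

\vskip0.2cm
\noindent{\bf Step 2: Proof of (b).}
Since $g_d(0+)=0$ and $g_d$ is not nondecreasing, there are $K>0$ and $\rho_1<\rho_2<\rho_3$ with
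$$
g_d(\rho_1)<K,\qquad g_d(\rho_2)>K,\qquad g_d(\rho_3)<K .
$$
Put $\xi=\sqrt\eps\,z$, $w=\hat w/\sqrt\eps$ and $\rho=\eps\hat\rho$. Then \eqref{ode} becomes
$$
\frac{\hat w_z}{\hat w}=\frac{(d-1)\eps c^2}{z\big((\hat w+\eps z)^2-\eps c^2\big)},\qquad
\frac{\hat\rho_z}{\hat\rho}=-\frac{(d-1)(\hat w+\eps z)\hat w}{z\big((\hat w+\eps z)^2-\eps c^2\big)} .
$$
Solve this on $[\rho_3^{-1/d},\rho_1^{-1/d}]$, starting from $\hat w=K$ and $\hat\rho=z^{1-d}/K$ at the left endpoint. Since $c$ is bounded near the vacuum, $\hat w\to K$ and $\hat\rho\to z^{1-d}/K$ uniformly as $\eps\to0$. Consequently
$$
\rho_*\to z^{-d},\qquad p(\rho_*)-p_*\to z^{1-d}\big(g_d(z^{-d})-K\big).
$$
For small $\eps$, the function $p(\rho_*)-p_*$ therefore changes sign twice.

Continue this solution toward $\xi=\infty$. Then $w$ increases and $\rho$ decreases, so $q>2c$ persists. By \eqref{ode}, $(\log w)'=O(\xi^{-3})$, so $w$ is bounded, and then $(\log\rho)'=O(\xi^{-2})$. Both functions have finite positive limits $V_0$ and $\rho_0$. Our solution is the outer flow for these data, and \eqref{root} has two roots. The sign changes persist for nearby data.

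\vskip0.2cm
\noindent{\bf Step 3: Proof of (c).}
With $(\rho_0,V_0)$ as above, solve \eqref{ode} from the \emph{outflow} datum $\rho=\rho_0$, $v:=-w=V_0$ at infinity. Let $(\xi_0,\infty)$ be the maximal interval on which $D=\xi-v-c>0$. There $v>0$, $v'>0$ and $\rho'>0$.

By hypothesis, $c$ lies between two positive constants on $(0,\rho_0]$, so $\xi_0>0$. Since $(\log\rho)'=qv'/c^2$ and $q\le\xi$, the density has a positive limit at $\xi_0$. By maximality, $D\to0$ as $\xi\to\xi_0$.

Put $Z=v/D$. Then
$$
v'=BZ,\qquad D'=1-Gv',\qquad B=\frac{(d-1)c^2}{\xi(q+c)},\qquad G=1+\frac{\rho q\,c'(\rho)}{c^2}.
$$
Near $\xi_0$, both $B$ and $G$ lie between positive constants; for $G$ this follows from $q-c\to0$ and $(\rho c)'>0$. We compute
$$
Z'=\frac ZD\,(B-1+GBZ).
$$
So $Z'>0$ whenever $Z$ is large, and $Z$ stays bounded as $\xi$ decreases to $\xi_0$. It follows that $v'$ and $\rho'$ are bounded and that $v(\xi_0+)=0$. Extending by a state at rest for $\xi<\xi_0$ gives a Lipschitz profile.

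Let $(\rho,u)$ be the resulting solution. Then $(\rho,-u)(1-t,x)$ is a locally Lipschitz solution on $0\le t<1$ with Lipschitz initial datum. It converges to \eqref{noh} as $t\to1$. Continue it by either of the two Noh solutions. \qed

\section{Proof of Theorem \ref{thm_visc}}\label{secVisc}

Fix $T>1$; in this section $T$ is a time. We construct solutions of \eqref{NS} on $[1,T]$ which converge to $U$ as $\nu\to0$, with values in a compact set independent of $T$. This suffices. Indeed, $U^\nu(1+(T-1)t,(T-1)x)$ solves \eqref{NS} with viscosity $\nu/(T-1)$ and converges to $U(t+(T-1)^{-1},x)$. A diagonal sequence with $T\to\infty$ then gives the theorem.

Constants in $\lesssim$ and $O(\cdot)$ do not depend on $\nu$. Exponents denoted by $C$ do not depend on the integers $K$ and $N$ below. We write $\|\cdot\|$ for the $L^2(\RR^d)$ norm.

For radial flows, the viscous force is $\nu\Delta u=\nu\nabla\dv u$. Use the mass coordinate $m=\int_0^r\rho s^{d-1}ds$, with unknown $r(t,m)$, and let $X=r^d/d$. Then $\tau=X_m$, the radial velocity is $u=r_t$, and $\dv u=\tau_t/\tau$. The system \eqref{NS} becomes
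\begin{equation}\label{lag}
r_{tt}+r^{d-1}\Sigma_m=0,\qquad \Sigma=\pp(\tau)-\nu\,\tau_t/\tau .
\end{equation}
Let $\tau_c$ be the specific volume in the core of $U$, and $\tau_u$ its value just upstream of the shock. Put $j=\sigma/\tau_c$ and $J=\sigma^d/\tau_c$. The shock is at $m=Jt^d/d$.

\subsection{Step 1: An approximate solution}

\begin{lemma}\label{lem_app}
For every $K$ and all small $\nu$, there is a smooth radial flow $\bar r(t,m)$ on $[1,T]$ which solves \eqref{lag} with a right-hand side $f$ and has the following properties.
\begin{itemize}
\item[(i)] $(\bar\rho,\bar u)$ equals the core state for $r\le\sigma/2$. It takes values in a compact set independent of $\nu$ and $T$, and converges to $U$ in $C([1,T];L^2_{loc})$.
\item[(ii)] $\|f\|_{H^5}+\||x|f\|\lesssim\nu^K$.
\item[(iii)] Derivatives of $(\bar\rho,\bar u)$ of order $k$ are $O(\nu^{-k})$. There is a function $0\le\varpi\lesssim1/\nu$, supported within $O(\sqrt\nu)$ of the shock, such that
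$$
\int\varpi\,dm\lesssim1,\qquad \bar\tau_t=-J\varpi+O(1),\qquad |\nabla\bar\rho|+|\nabla\bar u|\lesssim1+\varpi .
$$
\end{itemize}
\end{lemma}

\begin{proof}
Set $\eps=\nu/t$, $\mu=m/t^d-J/d$ and $z=\mu/\eps$.

\emph{Inner expansion.} We look for
$$
X=\tau_cm+t^d\sum_{k\ge0}\eps^{k+1}Y_k(z),\qquad Y_k(-\infty)=0 .
$$
On functions of $(z,\eps)$, the derivatives act as
$$
\eps t^d\partial_m=\partial_z,\qquad \eps t\,\partial_t=-J\partial_z-\eps\big((d-1)z\partial_z+\eps\partial_\eps\big).
$$
At leading order, $\tau_0=\tau_c+Y_0'$ must solve
$$
J\tau_0'/\tau_0=\pp(\tau_c)-\pp(\tau_0)-j^2(\tau_0-\tau_c).
$$
By \eqref{RH} and convexity, the right-hand side is positive on $(\tau_c,\tau_u)$ and has simple zeros at both ends. We take for $\tau_0$ an increasing solution, which tends to $\tau_c$ and $\tau_u$ exponentially.

Let $\cP_k$ be the class of smooth functions which are exponentially small at $-\infty$, and equal to a polynomial of degree at most $k$ plus an exponentially small term at $+\infty$, with all derivatives. Then $Y_0\in\cP_1$. At order $k\ge1$ the equation is
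$$
\Big(J(Y_k'/\tau_0)'+\big(\pp'(\tau_0)+j^2\big)Y_k'\Big)'=F_k ,
$$
where $F_k$ is determined by $Y_0,\dots,Y_{k-1}$.

Suppose $Y_i\in\cP_{i+1}$ for $i<k$. Then $F_k$ decays at $-\infty$, because the core is an exact solution. In the expansions of $\tau$, $u$ and $r/t$, each power of $\eps$ carries at most one power of $z$. Hence $F_k\in\cP_{k-1}$. Integrate once from $-\infty$, and solve the resulting first-order equation with $Y_k'(0)=0$. Since $\pp'(\tau_c)+j^2<0<\pp'(\tau_u)+j^2$, we get $Y_k'\in\cP_k$. So $Y_k\in\cP_{k+1}$.

\emph{Outer expansion.} Replace each $Y_k$ by its polynomial part. This operation commutes with products and derivatives. By the degree bounds, it yields a formal power series in $(\mu,\eps)$ which solves \eqref{lag} formally.

For $\mu\ge0$, put $y=m^{1/d}$ and look for
$$
X=\sum_{k\ge0}\nu^ky^{d-k}Z_k(t/y),
$$
where the first term is the outer flow of $U$. For $k\ge1$, $Z_k$ solves a linear second-order ODE on the compact interval $[0,(d/J)^{1/d}]$, with a source determined by the previous terms. Its leading coefficient is a positive multiple of $1-c^2/q^2$, where $q$ is as in Section \ref{secRadial}. This is positive on the whole interval, so the ODE is regular.

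At the endpoint $\mu=0$, prescribe the Cauchy data given by the formal series. For $k=0$, these are the data of $U$. A regular ODE determines all Taylor coefficients from the first two. Therefore the Taylor series of the outer expansion is exactly the formal series.

\emph{Gluing.} Truncate both expansions at order $N$. Use the core for $\mu\le-2\sqrt\eps$, the inner sum for $|\mu|\le\sqrt\eps$, and the outer sum for $\mu\ge2\sqrt\eps$. Join them by smooth cutoffs. In the transition zones, the two expressions differ by $O(\nu^{N/2-C})$, with any fixed number of derivatives. The residual is $O(\nu^{N/2-C})$ for $|\mu|\le2\sqrt\eps$, and $O(\nu^{N+1}y^{-N-2})$ in the outer region. This gives (ii) for large $N$. Properties (i) and (iii) follow from the expansions, with $\varpi=\nu^{-1}\tau_0'(z)\mathbf 1_{\{|\mu|\le\sqrt\eps\}}$.
\end{proof}

Let $(\rho,u)$ be the local smooth solution of \eqref{NS} which equals $(\bar\rho,\bar u)$ at $t=1$. It is radial by uniqueness. In Eulerian variables, set $a=\rho-\bar\rho$ and $b=u-\bar u$. We work on a time interval where
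\begin{equation}\label{boot}
\|a\|_{H^5}+\|b\|_{H^4}\le\nu^{10}.
\end{equation}
By the standard local theory, the solution can be continued as long as this bound holds.

\subsection{Step 2: A uniform estimate for the potentials}
In this step, barred and unbarred quantities are compared at the same $m$. Put
$$
\zeta=r-\bar r,\qquad V=X-\bar X,\qquad \ell=\log(\tau/\bar\tau),\qquad h=r^{1-d}u,\qquad \bar h=\bar r^{1-d}\bar u .
$$
Conservation of mass gives $|V|\lesssim|\int_0^ras^{d-1}ds|$. By \eqref{boot} and Lemma \ref{lem_app}(iii), this implies
\begin{equation}\label{small}
|\zeta|\lesssim\nu^{10}\min(r,1),\qquad |V_m|\le\nu,\qquad |u|\lesssim\min(r,1),\qquad |u_r|\lesssim1+\varpi .
\end{equation}

Equation \eqref{lag} reads $h_t+\Sigma_m=-(d-1)r^{d-2}h^2$. Define $\varphi$ by $\varphi=0$ at $t=1$ and
$$
\varphi_t=-(\Sigma-\bar\Sigma)+\cN,\qquad
\cN=\int_m^\infty\Big[(d-1)\big(r^{d-2}h^2-\bar r^{d-2}\bar h^2\big)+\bar r^{1-d}f\Big]dm' .
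$$
Then $\varphi_m=h-\bar h$. Let
$$
W=\varphi-\nu\ell,\qquad A=r^{2d-2},\qquad \Pi=-\pp'(\bar\tau)>0 .
$$
Since $X_t=Ah$, and since $\bar u$ vanishes near the origin,
\begin{equation}\label{VW}
V_t=A(W+\nu\ell)_m+O(|V|),\qquad W_t=\Pi V_m+O(V_m^2)+\cN .
\end{equation}

To bound $\cN$, write
$$
r^{d-2}h^2-\bar r^{d-2}\bar h^2=\psi\,\varphi_m+(r^{d-2}-\bar r^{d-2})\bar h^2,\qquad \psi=r^{d-2}(h+\bar h).
$$
By \eqref{small}, $|\psi|\lesssim\min(1,1/r)$ and $r|\psi_r|\lesssim1+\varpi$. Integrate the term $\psi\varphi_m$ by parts. Treat the part containing $\varpi$ by the Cauchy--Schwarz inequality. For all other integrals use Hardy's inequality,
$$
\Big\|\int_r^\infty F(s)\,\frac{ds}s\Big\|\le\frac2d\|F\| .
$$
This gives
$$
\|\cN\|\lesssim\|\varphi\|+\|\zeta\|+\Big(\int\varpi\varphi^2dm\Big)^{1/2}+\nu^K .
$$
Since $|\ell|\lesssim|V_m|$ and $\varpi\lesssim1/\nu$, we conclude that
\begin{equation}\label{Nbound}
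\|\cN\|^2\lesssim\|W\|^2+\|\zeta\|^2+\int\varpi W^2dm+\nu\|V_m\|^2+\nu^{2K}.
\end{equation}

Consider the energy
$$
\mathcal E=\frac12\int\Big(\frac{V^2}A+\frac{W^2}\Pi\Big)dm ,
$$
which is comparable to $\|\zeta\|^2+\|W\|^2$. Differentiate it using \eqref{VW}. The terms $VW_m$ and $WV_m$ cancel after integration, and the viscous term gives $-\nu\int V_m\ell\,dm\le-c_0\nu\|V_m\|^2$ for some $c_0>0$. Also $|(1/A)_t|\lesssim1/A$. Genuine nonlinearity provides the good term at the shock:
$$
(1/\Pi)_t=\pp''(\bar\tau)\,\bar\tau_t/\Pi^2\le-2c_0\varpi+O(1),
$$
after decreasing $c_0$ if necessary. Using $|V_m|\le\nu$ for the quadratic term, we obtain
$$
\mathcal E'+c_0\nu\|V_m\|^2+c_0\int\varpi W^2dm\lesssim\mathcal E+\|W\|\big(\nu\|V_m\|+\|\cN\|\big).
$$
Now use \eqref{Nbound}, Young's inequality and Gronwall's lemma. As $\mathcal E(1)=0$,
\begin{equation}\label{low}
\sup_t\big(\|\zeta\|^2+\|W\|^2\big)+\nu\int\|V_m\|^2dt\lesssim\nu^{2K}.
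\end{equation}

We return to Eulerian variables. We have $|a|\lesssim|V_m|+|\zeta|/\nu$ and $\nabla\varphi=\rho b+O(|\zeta|/\nu)$. Testing the second identity with $b$ gives
$$
\|b\|^2\lesssim\|\varphi\|\,\|\dv b\|+\|b\|\,\|\zeta\|/\nu .
$$
Together with \eqref{boot} and \eqref{low}, this yields
\begin{equation}\label{L2}
\int\|(a,b)\|^2dt\lesssim\nu^{K-C}.
\end{equation}

\subsection{Step 3: Higher derivatives}
In this step, rescale $(t,x)$ by $1/\nu$, so that the viscosity is $1$. All derivatives of $(\bar\rho,\bar u)$ are now bounded, and
\begin{equation}\label{scaled}
|\nabla\bar u|\lesssim\nu\varpi+\nu,\qquad \dv\bar u=-J\nu\varpi/\bar\tau+O(\nu).
\end{equation}
By \eqref{boot}, $\|a\|_{H^5}+\|b\|_{H^4}\le\nu$ in the new variables. With $D=\partial_t+u\cdot\nabla$,
\begin{equation}\label{pert}
Da+\rho\dv b=-b\cdot\nabla\bar\rho-a\dv\bar u,\qquad \rho Db+p'(\rho)\nabla a-\Delta b=H-\rho f .
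\end{equation}
Here $H$ is a smooth function of $(a,b)$ and the background, which vanishes when $a=0$ and $b=0$.

Let $G=\nabla a+\rho^2b$. Since $\Delta b=\nabla\dv b$, the second derivatives of $b$ cancel in the equation for $G$:
$$
DG+\rho p'(\rho)G=-(\nabla u)^T\nabla a-(\dv\bar u)\nabla a+\mathcal R .
$$
By the product estimates in $H^4$,
$$
\|\mathcal R\|_{H^4}\lesssim\|a\|_{H^4}+\|b\|_{H^5}+\nu\|a\|_{H^5}+\|f\|_{H^4}.
$$
Apply four derivatives to the equation for $G$. Apart from the damping term, the only terms of top order in $a$ which are not small are bounded pointwise by $C_0|\nabla\bar u||\nabla^4G|$.

We absorb them with the weight $\omega=\bar\tau^\Lambda$. By \eqref{scaled},
$$
\frac{D\omega}\omega=\Lambda\big(\dv\bar u+b\cdot\nabla\log\bar\tau\big)=-\Lambda J\nu\varpi/\bar\tau+O(\Lambda\nu).
$$
Fix $\Lambda$ large, and then take $\nu$ small. Multiplying by $\omega\nabla^4G$ and integrating gives, for some $c_1>0$,
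\begin{equation}\label{Gest}
\frac d{dt}\int\omega|\nabla^4G|^2+c_1\|\nabla^4G\|^2\lesssim\|a\|_{H^4}^2+\|b\|_{H^5}^2+\|f\|_{H^4}^2 .
\end{equation}

The second equation in \eqref{pert} is parabolic. Divide it by $\rho$, apply four derivatives, and multiply by $\nabla^4b$. Integrate the pressure and viscous terms by parts once. This gives
\begin{equation}\label{best}
\frac d{dt}\|\nabla^4b\|^2+c_1\|\nabla^5b\|^2\lesssim\|a\|_{H^4}^2+\|b\|_{H^4}^2+\|f\|_{H^4}^2 .
\end{equation}
Finally, \eqref{pert} shows that $\frac d{dt}\|(a,b)\|^2\lesssim\|(a,b)\|_{H^2}^2+\|f\|^2$.

Add large multiples of the last two inequalities to \eqref{Gest}. Then interpolate the $H^4$ norms between $L^2$ and $H^5$. We obtain a functional $E$, comparable to $\|a\|_{H^5}^2+\|b\|_{H^4}^2$, with $E=0$ initially and
\begin{equation}\label{high}
E'\lesssim\|(a,b)\|^2+\|f\|_{H^4}^2 .
\end{equation}

\subsection{Conclusion}
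Returning to the original variables costs a fixed power of $\nu$. By \eqref{L2}, \eqref{high} and Lemma \ref{lem_app}(ii),
$$
\|a\|_{H^5}^2+\|b\|_{H^4}^2\lesssim\nu^{K-C}.
$$
Choose $K>C+22$. For small $\nu$ this strictly improves \eqref{boot}. The solution therefore exists on $[1,T]$ and satisfies \eqref{boot} there. By Lemma \ref{lem_app}(i), it stays in a fixed compact set and converges to $U$. \qed

\begin{thebibliography}{99}

\bibitem{CCVW} G. Chen, J. Cheng, A. F. Vasseur and Y. Wang, Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier--Stokes equations, arXiv:2610.10341.

\bibitem{CFK} G. Chen, C. Faile and S. G. Krupa, Quantitative weak-BV stability of ``wild'' solutions to compressible Euler equations, with a view towards higher systems, arXiv:2509.16432.

\bibitem{CKV} G. Chen, S. G. Krupa and A. F. Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, Arch. Ration. Mech. Anal. 246 (2022).

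\bibitem{Cheng} J. Cheng, Uniqueness \& weak-BV stability in the large for isothermal gas dynamics, arXiv:2501.16244.

\bibitem{CDK} E. Chiodaroli, C. De Lellis and O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, Comm. Pure Appl. Math. 68 (2015).

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{Elling1} V. Elling, A possible counterexample to well posedness of entropy solutions and to Godunov scheme convergence, Math. Comp. 75 (2006).

\bibitem{Elling2} V. Elling, Instability of strong regular reflection and counterexamples to the detachment criterion, SIAM J. Appl. Math. 70 (2009).

\bibitem{GK} V. Giri and H. Kwon, On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations, arXiv:2109.12165.

\bibitem{GKV} W. M. Golding, S. G. Krupa and A. F. Vasseur, Sharp $a$-contraction estimates for small extremal shocks, arXiv:2012.09261.

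\bibitem{GX} J. Goodman and Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, Arch. Rational Mech. Anal. 121 (1992).

\bibitem{HH} L. He and F. Huang, Nonlinear stability of large amplitude viscous shock wave for general viscous gas, J. Differential Equations 269 (2020).

\bibitem{KV} M.-J. Kang and A. F. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems, Invent. Math. 224 (2021).

\bibitem{KM} C. Klingenberg and S. Markfelder, The Riemann problem for the multidimensional isentropic system of gas dynamics is ill-posed if it contains a shock, Arch. Ration. Mech. Anal. 227 (2018).

\bibitem{Krupa} S. G. Krupa, The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture, arXiv:2609.09353.

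\bibitem{LV} N. Leger and A. Vasseur, Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations, Arch. Ration. Mech. Anal. 201 (2011).

\bibitem{Majda} A. Majda, The stability of multidimensional shock fronts, Mem. Amer. Math. Soc. 41 (1983), no. 275.

\bibitem{MZ} C. Mascia and K. Zumbrun, Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems, Arch. Ration. Mech. Anal. 172 (2004).

\bibitem{McCann} R. J. McCann, A convexity principle for interacting gases, Adv. Math. 128 (1997).

\bibitem{Noh} W. F. Noh, Errors for calculations of strong shocks using an artificial viscosity and an artificial heat flux, J. Comput. Phys. 72 (1987).

\bibitem{PS} K. A. Pericak-Spector and S. J. Spector, Nonuniqueness for a hyperbolic system: cavitation in nonlinear elastodynamics, Arch. Rational Mech. Anal. 101 (1988).

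\bibitem{Smith} R. G. Smith, The Riemann problem in gas dynamics, Trans. Amer. Math. Soc. 249 (1979).

\bibitem{VG} A. L. Velikovich and J. L. Giuliani, Solution of the Noh problem with an arbitrary equation of state, Phys. Rev. E 98 (2018).

\bibitem{ZZ} T. Zhang and Y. Zheng, Axisymmetric solutions of the Euler equations for polytropic gases, Arch. Rational Mech. Anal. 142 (1998).

\end{thebibliography}

\end{document}
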